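\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The Sample Complexity of Distinguishing Unlabeled Distributions}
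\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many samples does it take to tell two given discrete distributions apart? If the labels of the domain elements are known, the answer is the inverse of their squared Hellinger distance. If the labels are unknown, as in generalized uniformity testing and other label-invariant problems, the available answers require all probabilities to be small, or one of the distributions to be uniform, or a similar restriction.

In this work, we answer the unlabeled question for \emph{every} pair of distributions, up to a polylogarithmic factor in the answer itself. The sample complexity is given by an explicit formula in the two expected fingerprints, and it is attained by thresholding one \emph{linear} statistic. Maximizing the formula over pairs gives the sample complexity of any label-invariant property, up to logarithmic factors and a loss in the proximity parameter. We also show that the formula must lose a logarithmic factor, and that with two sample sources instead of one, expected fingerprints can lose a polynomial factor.
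\end{abstract}

\section{Introduction}

Distribution testing~\cite{GGR98,BFRSW13} asks how many independent samples are needed to decide whether an unknown distribution has a given property. Many of its central questions concern \emph{label-invariant} (or symmetric) properties, which depend only on the multiset of probabilities. Small support and high entropy are of this kind, and so is any property that makes sense when nothing is known about the domain.

Batu and Canonne~\cite{BC17} studied one such property, that of being uniform on an unknown set. They proved a lower bound for each individual instance: any non-uniform $\q$ takes $\Omega(1/\|\q\|_3)$ samples to distinguish, up to relabeling, from a suitable uniform distribution. Diakonikolas, Kane, and Stewart~\cite{DKS18} then found the optimal worst-case dependence on the proximity parameter. Behind the lower bound of~\cite{BC17} lies a more basic question.

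\begin{quote}
\emph{Given two distributions $\p$ and $\q$, how many samples are needed to distinguish an arbitrary relabeling of $\p$ from an arbitrary relabeling of $\q$?}
\end{quote}

All the relevant information is in the \emph{fingerprint} of the sample, which records how many elements were seen once, twice, and so on~\cite{BFRSW13}. The likelihood of a fingerprint is a permanent, however, so the Neyman--Pearson lemma gives little hold on the answer. The standard tool is Valiant's Wishful Thinking Theorem~\cite{Val11} (see also~\cite{RRSS09}), by which distributions with close moments are hard to distinguish. It is a sufficient condition only. Moreover, for a lower bound of $n$ samples it needs all probabilities to be well below $1/n$, apart from those on which $\p$ and $\q$ agree exactly. This restriction is essential to its proof, which treats the entries of the fingerprint as independent Poisson variables. Heavy elements make those entries strongly dependent.

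Other work gives partial answers. Valiant and Valiant~\cite{VV11} and Polyanskiy and Wu~\cite{PW19} use duality to show that linear estimators of additive functionals are near-optimal in the worst case. There the proof is free to construct its own hard instances. Gao~\cite{Gao18} and Chen and Wang~\cite{CW18} study unlabeled testing in asymptotic regimes. Han and Niles-Weed~\cite{HNW24} compare randomly permuted independent observations with i.i.d.\ ones; for Poisson counts with means at most $\lambda$, where $\lambda>1$, their $\chi^2$ bound is $\exp(O(\lambda^{3/2}))$. Closest to us, Blanc, Canonne, and Waingarten~\cite{BCW25} give a tester that is optimal for each instance, up to polylogarithmic factors, when $\p$ is uniform on a known domain. Their tester does not even need to know $\q$. As they point out, for general $\p$ such ignorance has a polynomial cost, by a result of Acharya et al.~\cite{ADJOPS12}. To our knowledge, the complexity for a general known pair had not been characterized.

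\subsection{Our Results}

Let $\opt(\p,\q)$ be the least number of samples with which an algorithm can accept every relabeling of $\p$ and reject every relabeling of $\q$, each with probability at least $2/3$. For a real $N>0$ and an integer $k\ge1$, let
\[
 \Phi^\p_k=\sum_i e^{-N\p_i}\frac{(N\p_i)^k}{k!}
\]
be the expected number of elements seen exactly $k$ times among $\Poi(N)$ samples from $\p$. Define
\begin{equation}\label{eq:D}
 D_N(\p,\q)=\sum_{k\ge1}\frac{\Big(\sum_{j\ge k}(\Phi^\p_j-\Phi^\q_j)\Big)^2}{\sqrt k+k\,(\Phi^\p_k+\Phi^\q_k)},
 \qquad
 N^*(\p,\q)=\inf\{N\ge2: D_N(\p,\q)\ge20\}.
\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all discrete distributions $\p,\q$, writing $N^*=N^*(\p,\q)$,
\[
 \frac{c\,N^*}{\ln^{36}N^*}\le \opt(\p,\q)\le 21N^*.
\]
The upper bound is attained by thresholding a linear function of the fingerprint. If $N^*=\infty$, then $\opt(\p,\q)=\infty$.
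\end{theorem}

The theorem places no condition on the probabilities. The supports may be infinite, and the logarithm involves only the sample complexity. Up to polylogarithmic factors, it is thus a Wishful Thinking Theorem that allows heavy elements and whose condition is also necessary. It shows as well that whatever any label-invariant test can distinguish with $n$ samples, a linear test can distinguish with $\tilde O(n)$.

Pairs in turn govern the testing of properties. For a label-invariant property $\cP$, let $N^*(\cP,\eps)$ be the supremum of $N^*(\p,\q)$ over $\p\in\cP$ and $\q$ with $\dtv(\q,\cP)>\eps$ (or $2$, if there is no such pair).

\begin{theorem}\label{thm:property}
Let $\cP$ be any label-invariant property of distributions over an unknown countable domain. The worst-case sample complexity of distinguishing $\q\in\cP$ from $\dtv(\q,\cP)>\eps$ is
\[
 \tilde\Omega\big(N^*(\cP,\eps)\big)\qquad\text{and}\qquad \tilde O\big(N^*(\cP,\eps/2)/\eps^4\big).
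\]
\end{theorem}

This should be compared with the canonical tester of~\cite{Val11}, whose optimality is proved for weakly continuous properties after relaxing both hypotheses. Here the hypothesis $\q\in\cP$ is kept exact, as it must be for non-tolerant problems such as generalized uniformity.

Our last result marks the limits of Theorem~\ref{thm:main}. Its second part concerns algorithms that sample from \emph{two} distributions on a common unlabeled domain. The joint fingerprint then counts the elements seen $j$ times in the first sample and $k$ times in the second.

\begin{theorem}\label{thm:limits}
There is a constant $c>0$ such that each of the following holds for infinitely many $n$.
\begin{enumerate}
\item There are $\p,\q$ with $\opt(\p,\q)=O(n)$ whose expected fingerprints are within $n^{-10}$ in $\ell_1$ for every $N\le cn\ln n$. In particular, $N^*(\p,\q)\ge cn\ln n$.
\item There are two pairs $(\p,\p')$ and $(\q,\q')$, distinguishable up to a common relabeling with $O(n)$ samples, whose expected joint fingerprints are within $n^{-10}$ in $\ell_1$ for every $N\le cn^{3/2}/\ln n$.
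\end{enumerate}
\end{theorem}

\subsection{Overview and Techniques}

The upper bound in Theorem~\ref{thm:main} is a short variance computation. The work is in the lower bound: closeness of \emph{expectations} with $N$ samples has to force closeness in \emph{total variation} with $n=N/\operatorname{polylog}N$ samples.

The law of the $n$-sample fingerprint is a convolution product $\prod_i g_i$, with one factor per element. By Newton's identities, a product of $m$ factors is a polynomial in the power sums $\sum_i g_i^r$, $r\le m$. A sample of size $N\ge rn$ can be split into $r$ samples of size $n$, so each of these power sums is a linear function of the expected $N$-sample fingerprint. This handles distributions with about $\log N$ elements of similar probability. Centered expansions in symmetric polynomials have been used in related settings by Roos~\cite{Roos00}, Daskalakis and Papadimitriou~\cite{DP15}, and Han and Niles-Weed~\cite{HNW24}, and we rely on one too.

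For general distributions, we cut the sorted elements into groups of about $\log N$. The obstacle is that the expected fingerprint reveals only a sum over all groups. The individual groups of $\p$ and $\q$ need not match. Our main idea is to apply the same Newton polynomial to \emph{fractional groups}, which are signed measures that need not come from any set of elements. We show that the result is still a probability distribution. We also show that the product of two such distributions depends only on the sum of the two measures, up to an error $N^{-\omega(1)}$ (Lemma~\ref{lem:group}). Mass can therefore be passed between neighboring groups polynomially many times at no noticeable cost, until the groups of $\p$ have become those of $\q$.

When the expected fingerprints differ, some mass must also move from count $k$ to count $k-1$. The amount is the inner sum in~\eqref{eq:D}. We share it equally among the elements whose counts are near $k$, and $D_N$ bounds the total $\chi^2$ cost. Very light elements are removed beforehand by Poisson approximation, as in~\cite{Val11}, through a smooth cutoff.

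The argument uses the fact that counts lie on a line, where a flow is determined by its sources and sinks. With two sample sources the counts lie in a plane, and mass can circulate around a loop while barely changing the expected fingerprint. This is the construction behind Theorem~\ref{thm:limits}.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and tools. The upper bounds of Theorems~\ref{thm:main} and~\ref{thm:property} are in Section~\ref{sec:upper}, and their lower bounds are in Section~\ref{sec:lower}. Section~\ref{sec:limits} proves Theorem~\ref{thm:limits}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}

We take the domain to be $\{1,2,\dots\}$ and write $\N=\{0,1,\dots\}$. A \emph{relabeling} of $\p$ is a distribution with the same multiset of nonzero probabilities. Except in Sections~\ref{sec:property} and~\ref{sec:limits}, distributions are sorted in nonincreasing order.

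Among $\Poi(N)$ samples from $\p$, the counts $Y_i\sim\Poi(N\p_i)$ are independent. The fingerprint is $(F_k)_{k\ge1}$, where $F_k=|\{i:Y_i=k\}|$, and we denote its law by $\cF_N(\p)$. This makes sense for any summable sequence of nonnegative weights. We put
\[
 Z_k=\sum_{j\ge k}F_j,\qquad \Delta_k=\E_\p Z_k-\E_\q Z_k,\qquad w_k=\sqrt k+k(\Phi^\p_k+\Phi^\q_k),
\]
so that $D_N=\sum_k\Delta_k^2/w_k$. These quantities always refer to the rate $N$.

We identify a finite signed measure on fingerprints with its generating series in variables $z_1,z_2,\dots$, so that multiplication is convolution. A distribution $g$ on $\N$ is identified with $g(0)+\sum_{x\ge1}g(x)z_x$. Thus $1$ is the point mass at $0$, and $\cF_N(\p)=\prod_i\Poi(N\p_i)$. Absolute values and inequalities are taken coefficientwise, and $\|\cdot\|$ is the $\ell_1$ norm. Total mass is multiplicative, $|uv|\le|u||v|$, and $\|uv\|\le\|u\|\|v\|$. For a summable nonnegative sequence $\beta$, we let $\Pi(\beta)$ be the law of a fingerprint with independent $\Poi(\beta_x)$ entries, $x\ge1$.

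We write $\ell=\lceil\ln N\rceil$. Whenever $\ell$ appears, $N$ is assumed to exceed a large absolute constant, and asymptotic notation refers to $N\to\infty$, uniformly in everything else. A quantity is \emph{tiny} if it is at most $e^{-\Omega(\ell^2)}$. It remains tiny when multiplied by $N^{O(1)}=e^{O(\ell)}$.

\subsection{Useful results from previous work}

\begin{theorem}[Roos~\cite{Roos99}; see also~\cite{Val11}]\label{thm:roos}
There is an absolute constant $C$ such that the following holds. If $g_1,g_2,\dots$ are distributions on $\N$ and the sequence $\beta_x=\sum_i g_i(x)$, $x\ge1$, is summable, then
\[
 \dtv\Big(\prod_i g_i,\ \Pi(\beta)\Big)\le C\sum_{x\ge1}\sup_i g_i(x).
\]
\end{theorem}
\noindent Roos proves this for finitely many $i$ and $x$, with the smaller quantity $\sum_i g_i(x)^2/\beta_x$ in place of the supremum. The form above follows by taking limits. The next fact is standard.

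\begin{fact}\label{fact:poisson}
(i) A test with $\Poi(N)$ samples and error at most $1/5$ yields one with $\lceil10N\rceil$ samples and error at most $1/3$. (ii) If $n\ge4$ and $\dtv(\cF_n(\p),\cF_n(\q))\le1/6$, then $\opt(\p,\q)>n/4$.
\end{fact}
\begin{proof}
Part (i) follows from Markov's inequality. For (ii), suppose that $s=\opt(\p,\q)\le n/4$. Relabel by a uniformly random permutation of $\{1,\dots,J\}$. Given the fingerprint, and given that all $s$ samples lie in this set, the samples have the same law under $\p$ and $\q$. Letting $J\to\infty$, the two $s$-sample fingerprints are at distance at least $1/3$. By Chebyshev's inequality, $\Poi(n)\ge s$ with probability at least $5/9$, and in that case we can subsample. Hence $\dtv(\cF_n(\p),\cF_n(\q))\ge5/27>1/6$.
\end{proof}

If $X$ is Poisson or binomial with mean $\mu$, the Chernoff bound and the inequality $x\ln(x/\mu)-x+\mu\ge(\sqrt x-\sqrt\mu)^2$ give
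\begin{equation}\label{eq:chernoff}
 \Pr\big[|\sqrt X-\sqrt\mu|\ge s\big]\le2e^{-s^2}.
\end{equation}
Consequently, for every distribution $\p$,
\begin{equation}\label{eq:tails}
 \sum_i\Pr\big[|\sqrt{Y_i}-\sqrt{N\p_i}|>\ell/2\big]\quad\text{is tiny.}
\end{equation}
Indeed, \eqref{eq:chernoff} covers the at most $N$ indices with $N\p_i>1$. For any other index the event forces $Y_i\ge\ell^2/4$, which has probability at most $N\p_i/\lceil\ell^2/4\rceil!$.

\subsection{Some structural results}

The first lemma will be used to compare light elements. The second shows that a bound on $D_N$ roughly aligns the sorted probabilities.

\begin{lemma}\label{lem:compare}
For summable nonnegative $\beta,\beta'$, we have $\dtv(\Pi(\beta),\Pi(\beta'))^2\le\sum_x(\sqrt{\beta_x}-\sqrt{\beta'_x})^2$. In particular, let $T(k,x)\ge0$ have row sums $T_k=\sum_{x\ge1}T(k,x)\le1$, and let $\beta^\p_x=\sum_{k\ge1}\Phi^\p_kT(k,x)$. Then
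\[
 \dtv(\Pi(\beta^\p),\Pi(\beta^\q))^2\le\sum_{k\ge1}T_k\Big(\sqrt{\Phi^\p_k}-\sqrt{\Phi^\q_k}\Big)^2.
\]
\end{lemma}
\begin{proof}
Let $h=\sum_x(\sqrt{\beta_x}-\sqrt{\beta'_x})^2$. The Hellinger affinity of the two laws is $e^{-h/2}$, so $\dtv^2\le1-e^{-h}\le h$. For the second claim, apply for each $x$ the triangle inequality in $\ell_2$ with weights $T(\cdot,x)$.
\end{proof}

\begin{lemma}\label{lem:align}
If $D_N(\p,\q)\le20$, then $|\sqrt{N\p_i}-\sqrt{N\q_i}|\le3\ell$ for every $i$.
\end{lemma}
\begin{proof}
By symmetry, suppose that $\sqrt{N\p_i}>a+3\ell$, where $a=\sqrt{N\q_i}$. Then $i\le N$. Let $J=\{k:a+\ell\le\sqrt k\le a+2\ell\}$ and
\[
 u_k=\E_\p Z_k-i+\tfrac12,\qquad v_k=i-\tfrac12-\E_\q Z_k.
\]
By~\eqref{eq:tails} and sortedness, for $k\in J$ we have $\E_\p Z_k\ge i-o(1)$ and $\E_\q Z_k\le i-1+o(1)$. Hence $u_k\ge1/3$ and $1/3\le v_k\le N$ on $J$. Also $\Delta_k=u_k+v_k$, $\Phi^\p_k=u_k-u_{k+1}$, and $\Phi^\q_k=v_{k+1}-v_k$.

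Let $J'$ consist of those $k$ with $k,k+1\in J$ and $v_{k+1}\le2v_k$. Since $v$ is nondecreasing, $J'$ omits only $O(\ell)$ elements of $J$, each with $k^{-1/2}\le1/\ell$. Thus $s:=\sum_{k\in J'}k^{-1/2}\ge2\ell-O(1)$. On the other hand, Cauchy--Schwarz and telescoping give
\[
 s^2\le D_N\sum_{k\in J'}\frac{w_k}{k\Delta_k^2}
 \le20\sum_{k\in J'}\Big(\frac3{\sqrt k}+\frac{u_k-u_{k+1}}{u_ku_{k+1}}+2\,\frac{v_{k+1}-v_k}{v_kv_{k+1}}\Big)\le20(3s+9).
\]
So $s=O(1)$, a contradiction.
\end{proof}

\section{The Upper Bound}\label{sec:upper}

\subsection{Distinguishing two distributions}

The test weighs each tail count $Z_k$ by its signal $\Delta_k$, divided by the noise level $w_k$.

\begin{algorithm}[H]
\caption{Distinguishing $\p$ from $\q$ up to relabeling}\label{alg:pair}
\begin{algorithmic}[1]
\State Draw $\Poi(N)$ samples and compute $S=\sum_{k\ge1}(\Delta_k/w_k)Z_k$.
\State Accept if $S\ge(\E_\p S+\E_\q S)/2$, and reject otherwise.
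\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:upper}
On any relabeling of $\p$ or of $\q$, Algorithm~\ref{alg:pair} errs with probability at most $4/D_N(\p,\q)$.
\end{lemma}
\begin{proof}
Let $c_k=\Delta_k/w_k$. These coefficients are bounded and $\sum_kZ_k$ is the sample size, so all sums below converge absolutely. We have $\E_\p S-\E_\q S=D_N$. Under $\p$, the covariances $\Cov(Z_k,Z_j)=\sum_i\Cov(\mathbf 1_{Y_i\ge k},\mathbf 1_{Y_i\ge j})$ are nonnegative, and
\[
 \sum_j\Cov(Z_k,Z_j)=\sum_i\Cov(\mathbf 1_{Y_i\ge k},Y_i)=\sum_iN\p_i\Pr[Y_i=k-1]=k\Phi^\p_k.
\]
Using $c_kc_j\le(c_k^2+c_j^2)/2$, we get $\Var S\le\sum_kc_k^2\,k\Phi^\p_k\le D_N$. The same holds under $\q$, and Chebyshev's inequality finishes the proof.
\end{proof}

Choose $N\le2N^*$ with $D_N\ge20$. Lemma~\ref{lem:upper} and Fact~\ref{fact:poisson}(i) then give the upper bound of Theorem~\ref{thm:main}.

\subsection{Testing a label-invariant property}\label{sec:property}

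We now prove the upper bound of Theorem~\ref{thm:property}. Let $n=84N^*(\cP,\eps/2)$, which we may assume finite. By the bound just proved,
\begin{equation}\label{eq:easy}
 \opt(\p,\rr)\le n/4\quad\text{whenever $\p\in\cP$ and $\dtv(\rr,\cP)>\eps/2$.}
\end{equation}
Set $N=Cn\eps^{-4}\ln^{11}(n/\eps)$, $L=\ell^3/\eps^2$, and $K=L\ell^2$. For a large constant $C$, we have $N\ge nK^2\ell$.

\begin{algorithm}[H]
\caption{Testing $\cP$}
\begin{algorithmic}[1]
\State Draw $\Poi(N)$ samples, with counts $Y_i$ and fingerprint $F$.
\State Call $\p$ \emph{plausible} if $|\sqrt{Y_i}-\sqrt{N\p_i}|\le\ell$ for all $i$, and $\sum_{k\le K}\big(\sqrt{F_k}-\sqrt{\Phi^\p_k}\big)^2\le10K$.
\State Accept if some $\p\in\cP$ is plausible, and reject otherwise.
\end{algorithmic}
\end{algorithm}

Let $\q$ be the sampled distribution. Since $\Var F_k\le\Phi^\q_k$, we have $\E(\sqrt{F_k}-\sqrt{\Phi^\q_k})^2\le1$. By Markov's inequality and~\eqref{eq:tails}, $\q$ is plausible with probability at least $4/5$. This proves completeness.

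For soundness, suppose that $\dtv(\q,\cP)>\eps$ and that $\q$ and some $\p\in\cP$ are both plausible. Then
\[
 |\sqrt{N\p_i}-\sqrt{N\q_i}|\le2\ell\ \text{ for all }i,\qquad \sum_{k\le K}\Big(\sqrt{\Phi^\p_k}-\sqrt{\Phi^\q_k}\Big)^2\le40K.
\]
We will contradict~\eqref{eq:easy} by joining the light part of $\q$ to the heavy part of $\p$. Let $\phi(x)=e^{-Nx/L}$, and let the $U_i$ be independent and uniform on $[0,1]$. Put $S_\p=\{i:U_i\le\phi(\p_i)\}$ and $S_\q=\{i:U_i\le\phi(\q_i)\}$. Let $\rr$ consist of the weights $(\q_i)_{i\in S_\q}$ together with $(\p_i)_{i\notin S_\p}$.

\paragraph{The weights $\rr$ are close to $\q$.}
If an index contributes two weights, we place $\p_i$ on a fresh point. (We may relabel $\q$ to make room, as this preserves its distance to $\cP$.) Let $x\le x'$ be the two numbers $\p_i,\q_i$. Index $i$ contributes at most
\[
 (1-\phi(x))(x'-x)+(\phi(x)-\phi(x'))\,x'
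\]
to $\E\|\rr-\q\|_1$. The function $u\mapsto e^{-u^2/L}$ is $L^{-1/2}$-Lipschitz, so $1-\phi(x)\le\sqrt{Nx/L}$ and $\phi(x)-\phi(x')\le2\ell/\sqrt L$. Also $x'-x\le4\ell\sqrt{x'/N}$. The contribution is therefore at most $6\ell x'/\sqrt L$, and $\E\|\rr-\q\|_1\le12\eps/\sqrt\ell$.

\paragraph{The weights $\rr$ are hard to distinguish from $\p$.}
Let $\gamma_i=\Poi(n\p_i)$ and $\beta^\p_x=\sum_i\phi(\p_i)\gamma_i(x)$ for $x\ge1$. The sum of $\phi(\p_i)$ over indices with $N\p_i>K$ is tiny, so we may ignore these indices in both $S_\p$ and $\beta^\p$. All other indices satisfy $\gamma_i(x)\le\tau^x/x!$, where $\tau=nK/N=o(1)$. By Theorem~\ref{thm:roos}, $\prod_{i\in S_\p}\gamma_i$ is $o(1)$-close to $\Pi(\hat\beta)$, where $\hat\beta_x=\sum_{i\in S_\p}\gamma_i(x)$. Moreover,
\[
 \E\sum_x\Big(\sqrt{\hat\beta_x}-\sqrt{\E\hat\beta_x}\Big)^2\le\sum_x\frac{\Var\hat\beta_x}{\E\hat\beta_x}\le\sum_{x\ge1}\frac{\tau^x}{x!}=o(1).
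\]
By Lemma~\ref{lem:compare}, with probability $1-o(1)$ the product $\prod_{i\in S_\p}\gamma_i$ is $o(1)$-close to $\Pi(\beta^\p)$. The same holds for $\q$. Now $\beta^\p_x=\sum_k\Phi^\p_kT(k,x)$, where
\[
 T(k,x)=\binom kx\Big(\frac nN\Big)^x\Big(1-\frac nN-\frac1L\Big)^{k-x},\qquad T_k\le\min\{kn/N,\ e^{-k/L}\}.
\]
Lemma~\ref{lem:compare} gives $\dtv(\Pi(\beta^\p),\Pi(\beta^\q))^2\le40K^2n/N+2Ne^{-\ell^2}=o(1)$. The remaining weights of $\p$ and $\rr$ coincide.

\medskip
Some outcome of the $U_i$ therefore has $\|\rr-\q\|_1=o(\eps)$ and $\dtv(\cF_n(\p),\cF_n(\rr))=o(1)$. In particular the sample sizes $\Poi(n)$ and $\Poi(n\|\rr\|_1)$ are $o(1)$-close, so normalizing $\rr$ changes $\cF_n(\rr)$ by $o(1)$. The normalized $\rr$ is more than $\eps/2$ away from $\cP$, and $\opt(\p,\rr)>n/4$ by Fact~\ref{fact:poisson}(ii). This contradicts~\eqref{eq:easy}. Hence the algorithm rejects whenever $\q$ is plausible, and Fact~\ref{fact:poisson}(i) completes the proof.\qed

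\section{The Lower Bound}\label{sec:lower}

This section proves the following statement.

\begin{theorem}\label{thm:lower}
If $D_N(\p,\q)\le20$ and $n=N/\ell^{36}$, then $\dtv(\cF_n(\p),\cF_n(\q))=o(1)$, uniformly in $\p$ and $\q$.
\end{theorem}

By Fact~\ref{fact:poisson}(ii), it follows that $\opt(\p,\q)>N/(4\ell^{36})$ for every $N<N^*$ above an absolute constant. Since also $\opt(\p,\q)\ge1$, this is the lower bound of Theorem~\ref{thm:main}. A tester for a label-invariant property distinguishes every pair in the definition of $N^*(\cP,\eps)$, so the lower bound of Theorem~\ref{thm:property} follows as well.

For the rest of the section we assume that $D_N(\p,\q)\le20$, and we set
\[
 M=\lceil N\rceil,\quad R=4\ell,\quad t=\frac{nR}N=4\ell^{-35},\quad y_0=\ell^{16},\quad K=4Ry_0,\quad \kappa=\ell^{-5},\quad \eta=\ell^{-2}.
\]
We view a sample at rate $N$ as $R$ independent blocks. Keeping each sample of one block with probability $t$ gives a sample at rate $n$.

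\subsection{Removing the light elements}

An element seen $y$ times in a block has count $B_y=\Bin(y,t)$ after thinning. We want this law to change slowly with $y$ in a multiplicative sense, which fails for small $y$. We therefore fade out the small counts. Let
\[
 H_y=\psi_yB_y+(1-\psi_y),\qquad
 \psi_y=\begin{cases}0&\text{if }y\le y_0,\\ \min\{1,e^{\ell^2(y/y_0-2)}\}&\text{if }y>y_0.\end{cases}
\]

\begin{lemma}\label{lem:kernel}
There are distributions $G(u)$ on $\N$, indexed by real $u$, such that
\begin{enumerate}
\item[(a)] $G(u)\le e^{\kappa|u-v|}G(v)$ for all $u,v$;
\item[(b)] $G(u)$ is the same for all $u\le\ell^8$;
\item[(c)] $\|G(\sqrt y)-H_y\|$ is tiny for every integer $0\le y\le N$.
\end{enumerate}
\end{lemma}
\begin{proof}
We claim that, for all integers $y,y'\in[y_0,N]$,
\begin{equation}\label{eq:chain}
 e^{-\frac\kappa2|\sqrt y-\sqrt{y'}|}H_{y'}\le H_y+(\text{a nonnegative measure of tiny mass}).
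\end{equation}
It suffices to treat adjacent $y,y'$ and then chain at most $N$ inequalities. The errors only add up, because the exponential factors are at most $1$.

For the pair $\{y_0,y_0+1\}$, the claim holds since $\psi_{y_0+1}$ is tiny. Consider a pair $\{y-1,y\}$ with $y\ge y_0+2$. By~\eqref{eq:chernoff}, both binomials put all but tiny mass on those $x$ with $|\sqrt x-\sqrt{ty}|\le2\ell$. Such an $x$ is at most $y/2$, and
\[
 \frac{B_y(x)}{B_{y-1}(x)}=1+\frac{x-ty}{y-x}=1+O\Big(\ell\sqrt{t/y}+\ell^2/y\Big)=1+O\big(\ell^{-6}y^{-1/2}\big).
\]
Likewise $\psi_y/\psi_{y-1}=1+O(\ell^2/y)$. So, for these $x$, the ratio $H_y(x)/H_{y-1}(x)$ is $1+O(\ell^{-6}y^{-1/2})$ whenever $x\ge1$ or $y>2y_0$. If $y\le2y_0$, the same estimate holds at $x=0$, since both probabilities are $1-O(ty_0)=1-O(\ell^{-19})$. As $\frac\kappa2(\sqrt y-\sqrt{y-1})\ge\ell^{-5}y^{-1/2}/4$, the claim follows.

Define, by a pointwise maximum,
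\[
 \hat G(u)=\max_{y_0\le y\le N}e^{-\frac\kappa2|u-\sqrt y|}H_y,\qquad G(u)=\hat G(u)/\|\hat G(u)\|.
\]
Then $\hat G(u)\le e^{\frac\kappa2|u-v|}\hat G(v)$, which gives (a). For $u\le\sqrt{y_0}$, the measure $\hat G(u)$ is a multiple of $\hat G(\sqrt{y_0})$, which gives (b). For $y_0\le y\le N$, we have $\hat G(\sqrt y)\ge H_y$, and the excess is tiny by~\eqref{eq:chain}. Together with (b), this gives (c).
\end{proof}

For $\lambda\ge0$, let $g_\lambda=\E\,G(\sqrt X)$, where $X\sim\Poi(\lambda/R)$.

\begin{lemma}\label{lem:light}
We have
$\displaystyle\dtv(\cF_n(\p),\cF_n(\q))\le\dtv\Big(\prod_{i\le M}g_{N\p_i},\ \prod_{i\le M}g_{N\q_i}\Big)+o(1)$.
\end{lemma}
\begin{proof}
With $X_i\sim\Poi(N\p_i/R)$, let $\gamma_i=\E B_{X_i}=\Poi(n\p_i)$ and $\tilde\gamma_i=\E H_{X_i}$. For $x\ge1$ we have $\tilde\gamma_i(x)\le\gamma_i(x)$, and we put $\beta^\p_x=\sum_i(\gamma_i(x)-\tilde\gamma_i(x))$.

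The indices with $N\p_i\le K$ have $n\p_i=O(\ell^{-19})$. Taking products and sums over these indices, and applying Theorem~\ref{thm:roos} twice, we have up to $o(1)$ in total variation
\[
 \prod\gamma_i\approx\Pi\Big(\sum\gamma_i\Big)=\Pi\Big(\sum(\gamma_i-\tilde\gamma_i)\Big)\,\Pi\Big(\sum\tilde\gamma_i\Big)\approx\Pi\Big(\sum(\gamma_i-\tilde\gamma_i)\Big)\prod\tilde\gamma_i.
\]
For each of the at most $N$ other indices, $\|\gamma_i-\tilde\gamma_i\|\le2\Pr[X_i<2y_0]$ is tiny. Next, $N\p_i\le1$ for $i>M$, so $\sum_{i>M}\|\tilde\gamma_i-1\|$ is tiny by~\eqref{eq:tails}. For $i\le M$, the norm $\|\tilde\gamma_i-g_{N\p_i}\|$ is tiny by Lemma~\ref{lem:kernel}(c) and~\eqref{eq:chernoff}. Hence $\cF_n(\p)$ is $o(1)$-close to $\Pi(\beta^\p)\prod_{i\le M}g_{N\p_i}$, and similarly for $\q$.

It remains to compare the two Poisson factors. We have $\beta^\p_x=\sum_k\Phi^\p_kT(k,x)$, where $T(k,x)=\E[(1-\psi_X)B_X(x)]$ and $X\sim\Bin(k,1/R)$. The row sum $T_k$ is at most $kt/R=k\ell^{-36}$, and it is tiny for $k>K$. For $k\le K$, \eqref{eq:chernoff} gives
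\[
 (k+1)\Phi^\p_{k+1}=\sum_iN\p_i\Pr[Y_i=k]\le4K\Phi^\p_k+2Ne^{-K}.
\]
So both $w_k$ and $w_{k+1}$ are $O(K)(1+\Phi^\p_k+\Phi^\q_k)$. Now use $\Phi^\p_k-\Phi^\q_k=\Delta_k-\Delta_{k+1}$ and $(\sqrt a-\sqrt b)^2\le\frac{(a-b)^2}{a+b}\le1+\frac{(a-b)^2}{1+a+b}$ to get
\[
 \sum_{k\le K}\Big(\sqrt{\Phi^\p_k}-\sqrt{\Phi^\q_k}\Big)^2\le K+O(K)D_N=O(K).
\]
Since $\sum_k(\Phi^\p_k+\Phi^\q_k)\le2N$, Lemma~\ref{lem:compare} yields $\dtv(\Pi(\beta^\p),\Pi(\beta^\q))^2=O(K^2\ell^{-36})=O(\ell^{-2})$.
\end{proof}

\subsection{Estimating powers from a single count}

We next build an almost unbiased estimator of $g_\lambda^r$ from one $\Poi(\lambda)$ count. Given $y\in\N$, throw $y$ balls uniformly into $R$ bins, with loads $X_1,\dots,X_R$. Let $\xi_s(y)$ be the point of $[\sqrt{y/R}-\ell,\sqrt{y/R}+\ell]$ nearest to $\sqrt{X_s}$. For $0\le r\le R$ and a distribution $g$ on $\N$, define
\[
 \pi_r(y)=\E\prod_{s=1}^rG(\xi_s(y)),\qquad
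 \pi_r^g(y)=\E\prod_{s=1}^r\big(G(\xi_s(y))-g\big)=\sum_{j=0}^r\binom rj\pi_j(y)(-g)^{r-j}.
\]
The last equality holds because the loads are exchangeable. Each $\pi_r(y)$ is a probability distribution on fingerprints, and $\pi_r^g(y)$ has total mass zero for $r\ge1$.

\begin{lemma}\label{lem:powers}
Let $1\le r\le R$.
\begin{enumerate}
\item[(a)] If $Y\sim\Poi(\lambda)$, then $\|\E\,\pi_r(Y)-g_\lambda^r\|$ is tiny.
\item[(b)] The values $\pi_r(y)$, and hence the values $\pi_r^g(y)$, are the same for all $y\le\ell^2$.
\item[(c)] Let $g=G(u/\sqrt R)$. For arguments in $\{y\in\N:|\sqrt y-u|\le20\ell^2\}$,
\[
 |\pi_r^g(y)|\le\eta^rg^r,\qquad|\pi_r^g(y)-\pi_r^g(y-1)|\le\frac{\eta^rg^r}{\ell^2\sqrt y}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
With $\Poi(\lambda)$ balls, the loads are independent $\Poi(\lambda/R)$ variables. By~\eqref{eq:chernoff}, applied conditionally on $Y$, we have $\xi_s(Y)=\sqrt{X_s}$ for all $s$ except with tiny probability. This gives (a). Part (b) follows from Lemma~\ref{lem:kernel}(b).

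For (c), note that $|\xi_s(y)-u/\sqrt R|\le\ell+10\ell^{3/2}\le\ell^2$. Lemma~\ref{lem:kernel}(a) gives $|G(\xi_s(y))-g|\le\eta g$, and the first bound follows.

For the second bound, we may assume $\sqrt{y/R}>4\ell$, since otherwise the difference vanishes by Lemma~\ref{lem:kernel}(b). Couple the two experiments by adding one ball. Shifting the interval changes each $\xi_s$ by at most $1/\sqrt{Ry}$. The new ball changes one $\xi_s^2$ by at most $1$, and therefore that $\xi_s$ by at most $\sqrt{R/y}$. Thus $\sum_s|\xi_s(y)-\xi_s(y-1)|\le2\sqrt{R/y}$. On the range in question, Lemma~\ref{lem:kernel}(a) also gives $|G(\xi)-G(\xi')|\le2\kappa|\xi-\xi'|g$. Changing one factor at a time bounds the difference by $4\kappa\sqrt{R/y}\,\eta^{r-1}g^r$. Finally, $4\kappa\sqrt R=8\ell^{-9/2}\le\eta/\ell^2$.
\end{proof}

\subsection{Fractional groups}

Let $A$ be a finitely supported signed measure on $\N$. Working with formal series in $\zeta$ modulo $\zeta^{R+1}$, define $e_0[A],\dots,e_R[A]$ by
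\begin{equation}\label{eq:newton}
 \sum_ke_k[A]\,\zeta^k=\exp\Big(\sum_{r=1}^R\frac{(-1)^{r-1}}r\,\zeta^r\int\pi_r\,dA\Big).
\end{equation}
If the total mass of $A$ is an integer $m\in[1,R]$, we set $\sP[A]=e_m[A]$. To see what this means, suppose that $\int\pi_r\,dA=\sum_{i=1}^mh_i^r$ for all $r$, for some distributions $h_1,\dots,h_m$. Then~\eqref{eq:newton} equals $\prod_i(1+\zeta h_i)$, and $\sP[A]=\prod_ih_i$.

We call $A$ \emph{$g$-regular} if its mass is an integer in $[1,2\ell]$ and $|\int\pi_r^g\,dA|\le4\ell\eta^rg^r$ for $1\le r\le R$. The following lemma is the core of the proof.

\begin{lemma}\label{lem:group}
Let $A$ be $g$-regular, of mass $m$.
\begin{enumerate}
\item[(a)] $\sP[A]$ is a probability distribution.
\item[(b)] If $A'$ is $g$-regular of mass $m$, and $|\int\pi_r^g\,d(A-A')|\le\rho\,\eta^rg^r$ for $1\le r\le R$, then $|\sP[A']-\sP[A]|\le\rho\,\sP[A]$.
\item[(c)] If $A'$ is $g'$-regular of mass $m'$, for any $g'$, and $m,m'\ge\ell$, then
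\[
 \big\|\sP[A]\,\sP[A']-\sP[A+A']\big\|\le R\,4^{R+1}(4/\ell)^\ell=N^{-\omega(1)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma=\zeta/(1+\zeta g)$. For an indeterminate $\theta$, we have the formal identity
\[
 \ln(1+\zeta\theta)=\ln(1+\zeta g)+\ln\big(1+\sigma(\theta-g)\big).
\]
Modulo $\zeta^{R+1}$, both sides are polynomials in $\theta$ of degree at most $R$. Apply the linear substitution $\theta^j\mapsto\int\pi_j\,dA$, which sends $\theta^0$ to $m$ and $(\theta-g)^r$ to $\int\pi_r^g\,dA$. After exponentiating, we find that~\eqref{eq:newton} equals $(1+\zeta g)^m\sum_jc_j\sigma^j$, where
\begin{equation}\label{eq:centered}
 \sum_jc_j\sigma^j=\exp\Big(\sum_{r=1}^R\frac{(-1)^{r-1}}r\,\sigma^r\int\pi_r^g\,dA\Big).
\end{equation}
Extracting coefficients gives, with generalized binomial coefficients,
\begin{equation}\label{eq:ek}
 e_k[A]=\sum_{j=0}^k\binom{m-j}{k-j}c_j\,g^{k-j}\qquad(0\le k\le R).
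\end{equation}
Here $c_0=1$, and $c_j$ has total mass zero for $j\ge1$. By regularity, $|c_j|$ is at most $g^j$ times the coefficient of $\sigma^j$ in $(1-\eta\sigma)^{-4\ell}$. That is,
\begin{equation}\label{eq:cj}
 |c_j|\le\binom{4\ell+j-1}j\eta^jg^j\le(4/\ell)^jg^j.
\end{equation}

For (a), take $k=m$ in~\eqref{eq:ek}. Then $\sP[A]=\sum_{j\le m}c_jg^{m-j}$ has total mass one, and~\eqref{eq:cj} shows that $\sP[A]\ge g^m/2\ge0$.

For (b), observe that every measure on the segment from $A$ to $A'$ is $g$-regular. Differentiating~\eqref{eq:centered} along this segment and using~\eqref{eq:cj}, we get
\[
 |\sP[A']-\sP[A]|\le\rho\Big(\sum_{r\ge1}\eta^r\Big)\Big(\sum_{j\ge0}(4/\ell)^j\Big)g^m\le\frac\rho2\,g^m\le\rho\,\sP[A].
\]

For (c), the binomial coefficients in~\eqref{eq:ek} are at most $2^R$ in absolute value, so $\|e_k[A]\|\le2^{R+1}$ for all $k\le R$. If $k>m$, the terms with $j\le m$ vanish, because $0\le m-j<k-j$. Hence
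\[
 \|e_k[A]\|\le2^{R+1}(4/\ell)^\ell\qquad(m<k\le R).
\]
The corresponding bounds hold for $A'$. The exponent in~\eqref{eq:newton} is linear in $A$, and $m+m'\le R$, so
\[
 \sP[A+A']=\sum_{k=0}^{m+m'}e_k[A]\,e_{m+m'-k}[A'].
\]
The term $k=m$ is $\sP[A]\sP[A']$. In each of the at most $R$ other terms, one of the two indices exceeds the corresponding mass. Such a term has norm at most $4^{R+1}(4/\ell)^\ell$.
\end{proof}

\subsection{Moving mass between groups}

To each $i\le M$, assign the interval of integers
\[
 W_i=\{y\in\N:|\sqrt y-\sqrt{N\p_i}|\le4\ell\},
\]
which is contained in $[0,2N]$. For $k\ge1$, let $I_k=\{i\le M:k-1\in W_i\text{ and }k\in W_i\}$. Since $k^{-1/2}\le2(\sqrt k-\sqrt{k-1})$, every $i$ satisfies
\begin{equation}\label{eq:width}
 \sum_{k:\,i\in I_k}k^{-1/2}\le16\ell.
\end{equation}

Cut the sequence $1,\dots,M$ into \emph{runs} wherever $\sqrt{N\p_i}-\sqrt{N\p_{i+1}}>8\ell$. A run with at most $2\ell$ indices forms a single \emph{group}. Each longer run is divided into consecutive groups of sizes between $\ell$ and $2\ell$. Every $I_k$ lies within one run. Therefore,
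\begin{equation}\label{eq:big}
 \text{if two different groups meet the same $I_k$, then both have size at least $\ell$.}
\end{equation}
For a group $\Gamma$ with first index $i_0$, let $g_\Gamma=G(\sqrt{N\p_{i_0}/R})$. Every $y\in\bigcup_{i\in\Gamma}W_i$ has $|\sqrt y-\sqrt{N\p_{i_0}}|\le16\ell^2+4\ell$, so Lemma~\ref{lem:powers}(c) applies to these $y$ with $g=g_\Gamma$.

Write $A[k]=A(\{k,k+1,\dots\})$ for the tails of a measure. A \emph{configuration} is a sequence $\mathbf A=(A_i)_{i\le M}$, where $A_i$ is a signed measure on $W_i$ of total mass one, with $|A_i[k]|\le2$ for all $k$. If $i\notin I_k$, then $W_i$ forces the value of $A_i[k]$, which is $0$ or $1$. The tails $A_i[k]$ with $i\in I_k$ can be chosen freely in $[-2,2]$, and they determine the configuration. Summation by parts gives
\begin{equation}\label{eq:abel}
 \int f\,dA_i=f(\min W_i)+\sum_{k:\,i\in I_k}A_i[k]\,\big(f(k)-f(k-1)\big).
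\end{equation}
For $i\in\Gamma$ and $g=g_\Gamma$, it follows from~\eqref{eq:width}, \eqref{eq:abel}, and Lemma~\ref{lem:powers}(c) that $|\int\pi_r^g\,dA_i|\le(1+32/\ell)\eta^rg^r\le2\eta^rg^r$. So $A_\Gamma=\sum_{i\in\Gamma}A_i$ is $g_\Gamma$-regular. By Lemma~\ref{lem:group}(a), every configuration therefore defines a probability distribution
\[
 \sL(\mathbf A)=\prod_\Gamma\sP[A_\Gamma].
\]
This distribution essentially depends only on the sum of the configuration.

\begin{lemma}\label{lem:rearrange}
If two configurations satisfy $\sum_iA_i=\sum_iA_i'$, then $\|\sL(\mathbf A)-\sL(\mathbf A')\|=N^{-\omega(1)}$.
\end{lemma}
\begin{proof}
For each $k$ we have $\sum_{i\in I_k}A_i[k]=\sum_{i\in I_k}A'_i[k]$. As long as the tails at $k$ disagree, choose $i,j\in I_k$ with $A_i[k]>A'_i[k]$ and $A_j[k]<A'_j[k]$. Decrease $A_i[k]$ and increase $A_j[k]$ by the same amount, until one of them reaches its target. The result is again a configuration, and $A_i+A_j$ is unchanged. At most $M$ such moves for each $k\le2N$ transform $\mathbf A$ into $\mathbf A'$.

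A move within one group does not change $\sL$. A move between groups $\Gamma\ne\Gamma'$ preserves $A_\Gamma+A_{\Gamma'}$. By~\eqref{eq:big} and Lemma~\ref{lem:group}(c), it changes $\sP[A_\Gamma]\sP[A_{\Gamma'}]$ by $N^{-\omega(1)}$. All the other factors have norm one, so it changes $\sL$ by no more. Summing over the $O(N^2)$ moves proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $P_i$ and $Q_i$ be $\Poi(N\p_i)$ and $\Poi(N\q_i)$ conditioned on $W_i$. By Lemma~\ref{lem:align} and~\eqref{eq:chernoff}, the conditioning changes each law by a tiny amount. Both $\mathbf P=(P_i)$ and $\mathbf Q=(Q_i)$ are configurations.

\paragraph{The laws of $\mathbf P$ and $\mathbf Q$.}
Fix a group $\Gamma$ of size $m$. By Lemma~\ref{lem:powers}(a), $\int\pi_r\,dP_\Gamma$ is within a tiny $\delta$ of $\sum_{i\in\Gamma}g_{N\p_i}^r$ for all $r\le R$, and both have norm $m$. Interpolate linearly between these two sequences of power sums in~\eqref{eq:newton} and differentiate. This bounds $\|\sP[P_\Gamma]-\prod_{i\in\Gamma}g_{N\p_i}\|$ by the coefficient of $\zeta^m$ in $\delta\zeta(1-\zeta)^{-m-1}$. That coefficient is at most $4^m\delta$, which is tiny. Thus $\sL(\mathbf P)$ is within a tiny distance of $\prod_{i\le M}g_{N\p_i}$, and likewise for $\mathbf Q$. By Lemma~\ref{lem:light}, it suffices to show that $\dtv(\sL(\mathbf P),\sL(\mathbf Q))=o(1)$.

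\paragraph{An intermediate configuration.}
Let $m_k=|I_k|$ and
\[
 d_k=\sum_{i\le M}(P_i[k]-Q_i[k])=\sum_{i\in I_k}(P_i[k]-Q_i[k]),
\]
so that $|d_k|\le m_k$. Define a configuration $\mathbf A$ by setting, for $i\in I_k$,
\[
 A_i[k]=\begin{cases}Q_i[k]&\text{if }k\le\ell^2,\\ P_i[k]-d_k/m_k&\text{if }k>\ell^2.\end{cases}
\]
Then $\sum_iA_i=\sum_iQ_i$, so $\|\sL(\mathbf A)-\sL(\mathbf Q)\|=o(1)$ by Lemma~\ref{lem:rearrange}.

\paragraph{The cost of passing from $\mathbf P$ to $\mathbf A$.}
Let $k>\ell^2$ with $m_k\ge1$; in particular $k\le2N$. By~\eqref{eq:tails}, $|d_k-\Delta_k|$ is tiny. For every $i\notin I_k$, including $i>M$, the number $\sqrt k$ is more than $\ell/2$ away from both $\sqrt{N\p_i}$ and $\sqrt{N\q_i}$; here we use Lemma~\ref{lem:align} again. These indices together contribute a tiny amount to $\Phi^\p_k+\Phi^\q_k$. Each $i\in I_k$ contributes at most $2/\sqrt k$, by Stirling's formula. Hence $w_k\le4m_k\sqrt k$, and
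\begin{equation}\label{eq:energy}
 \sum_{k>\ell^2,\ m_k\ge1}\frac{d_k^2}{m_k\sqrt k}\le4D_N+o(1)=O(1).
\end{equation}

By~\eqref{eq:abel} and Lemma~\ref{lem:powers}(b,c), the measures $P_\Gamma$ and $A_\Gamma$ satisfy the hypothesis of Lemma~\ref{lem:group}(b) with
\[
 \rho_\Gamma=\frac1{\ell^2}\sum_{i\in\Gamma}\ \sum_{k>\ell^2:\,i\in I_k}\frac{|d_k|}{m_k\sqrt k}.
\]
So $\chi^2(\sP[A_\Gamma]\,\|\,\sP[P_\Gamma])\le\rho_\Gamma^2$. By Cauchy--Schwarz, \eqref{eq:width}, and~\eqref{eq:energy},
\[
 \sum_\Gamma\rho_\Gamma^2\le\frac{2\ell\cdot16\ell}{\ell^4}\sum_{i\le M}\ \sum_{k>\ell^2:\,i\in I_k}\frac{d_k^2}{m_k^2\sqrt k}=O(\ell^{-2}).
\]
Even if the fingerprint of each group is revealed separately, the $\chi^2$ divergence is at most $\prod_\Gamma(1+\rho_\Gamma^2)-1=o(1)$. Therefore $\dtv(\sL(\mathbf P),\sL(\mathbf A))=o(1)$, which completes the proof.
\end{proof}

\section{The Limits of Expected Fingerprints}\label{sec:limits}

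Both parts of Theorem~\ref{thm:limits} compare $m$ equally spaced points on a circle with their rotation by half a step. For $1\le h\le m$, let $\alpha_h=2\pi h/m$ and $\alpha'_h=\alpha_h+\pi/m$. Asymptotics in this section are as $m\to\infty$.

\begin{lemma}\label{lem:alias}
Let $\lambda_1,\dots,\lambda_d$ be trigonometric polynomials that are positive on the real line, and let $f(\alpha)$ be the joint law of independent $\Poi(\lambda_j(\alpha))$ variables. Let $s\ge1/m$. Suppose that on the lines $\operatorname{Im}\alpha=\pm s$ we have $\operatorname{Re}\lambda_j>0$ for all $j$, and $\sum_j(\operatorname{Im}\lambda_j)^2/(2\operatorname{Re}\lambda_j)\le b$. Then
\[
 \Big\|\sum_{h=1}^m\big(f(\alpha_h)-f(\alpha'_h)\big)\Big\|_1\le5m\,e^{b-sm}.
\]
\end{lemma}
\begin{proof}
For complex $\lambda$ with positive real part, $\sum_x|e^{-\lambda}\lambda^x/x!|=e^{|\lambda|-\operatorname{Re}\lambda}\le e^{(\operatorname{Im}\lambda)^2/(2\operatorname{Re}\lambda)}$. Shifting the contour of integration shows that the Fourier coefficients of $f$ satisfy $\|\hat f(k)\|_1\le e^{b-s|k|}$. The sum in the statement equals $2m\sum_{k\text{ odd}}\hat f(km)$, whose norm is at most $4me^{b-sm}/(1-e^{-2})$.
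\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
\emph{Part 1.} Let $J=13^m$, let $a_j=10mj$ for $j\le J$, and let $n=m\sum_ja_j^2$. Then $\ln n=\Theta(m)$. Define distributions on pairs $(j,h)$ by
\[
 n\p_{j,h}=a_j^2+a_j\cos\alpha_h,\qquad n\q_{j,h}=a_j^2+a_j\cos\alpha'_h.
\]
Draw $\Poi(n)$ samples. By~\eqref{eq:chernoff}, with probability $1-o(1)$ the count of each element identifies its index $j$. On this event, a label-invariant algorithm can compute
\[
 S=\sum_{j\le J}\prod_{h\le m}\frac{Y_{j,h}-a_j^2}{a_j}.
\]
Each product has second moment at most $3^m$. Its mean is $\prod_h\cos\alpha_h$ under $\p$ and $\prod_h\cos\alpha'_h$ under $\q$. These differ by $2^{2-m}$ in absolute value, because $\prod_h(x-\cos(\alpha_h+\theta))+2^{1-m}\cos m\theta$ is the monic Chebyshev polynomial of degree $m$ for every $\theta$. The squared gap between the two means of $S$ is therefore at least $J/12^m\to\infty$ times its variance. Hence $\opt(\p,\q)=O(n)$.

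Now let $s$ be a large constant, and let $N\le nm/\sinh^2s$. For each $j$, apply Lemma~\ref{lem:alias} to $\lambda(\alpha)=(N/n)(a_j^2+a_j\cos\alpha)$. Since $a_j\ge2\cosh s$ for large $m$, we may take $b=(N/n)\sinh^2s\le m$. The expected fingerprints differ by at most $5mJe^{m-sm}$, which is below $n^{-10}$ when $s$ is large enough. Finally, $D_N\le\max_k|\Delta_k|\sum_k|\Delta_k|\le2Nn^{-10}<20$.

\medskip\noindent
\emph{Part 2.} Let $n=100m^2$ and
\[
 \p_h=\frac{1+\frac12\cos\alpha_h}m,\qquad\p'_h=\frac{1+\frac12\sin\alpha_h}m.
\]
Define $(\q,\q')$ in the same way from the angles $\alpha'_h$. Draw $\Poi(n)$ samples from each source, with counts $Y_h,Y'_h$, and consider the symmetric statistic
\[
 V=\prod_{h\le m}\frac{2m}n\Big(\Big(Y_h-\frac nm\Big)+\mathrm i\Big(Y'_h-\frac nm\Big)\Big).
\]
The factors are independent, with means $e^{\mathrm i\alpha_h}$ or $e^{\mathrm i\alpha'_h}$ and variances at most $12m/n$. So $V$ has mean $1$ under one hypothesis and $-1$ under the other. Its variance is at most $e^{12m^2/n}-1<1/5$. The sign of $\operatorname{Re}V$ thus distinguishes the two pairs with error at most $1/5$.

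At rate $N$ and for $s\le1$, the two Poisson means have real parts at least $N/(5m)$ on $\operatorname{Im}\alpha=\pm s$. The squares of their imaginary parts add up to $(N/m)^2\sinh^2(s)/4$. So Lemma~\ref{lem:alias} applies with $b=s^2N/m$. Take $s=25\ln m/m$. For every $N\le m^3/(625\ln m)$ we have $b\le\ln m$, and the expected joint fingerprints differ by at most $5m^{-23}\le n^{-10}$.
\end{proof}

\begin{remark}
We have not optimized the exponent $36$. Theorems~\ref{thm:main} and~\ref{thm:limits} place the worst-case ratio $N^*/\opt$ between $\Omega(\ln N^*)$ and $O(\ln^{36}N^*)$. We conjecture that the former is the truth, but do not prove it. Finding a characterization for two sample sources also remains open. By Theorem~\ref{thm:limits}, it would have to detect circulations that leave expected fingerprints almost unchanged.
\end{remark}

\begin{thebibliography}{BFRSW13}

\bibitem[ADJ$^+$12]{ADJOPS12} J.~Acharya, H.~Das, A.~Jafarpour, A.~Orlitsky, S.~Pan, and A.~T.~Suresh. Competitive classification and closeness testing. In \emph{COLT}, 2012.

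\bibitem[BC17]{BC17} T.~Batu and C.~L.~Canonne. Generalized uniformity testing. In \emph{FOCS}, 2017. arXiv:1708.04696.

\bibitem[BCW25]{BCW25} G.~Blanc, C.~L.~Canonne, and E.~Waingarten. Instance-optimal uniformity testing and tracking. arXiv:2508.02637, 2025.

\bibitem[BFR$^+$13]{BFRSW13} T.~Batu, L.~Fortnow, R.~Rubinfeld, W.~D.~Smith, and P.~White. Testing closeness of discrete distributions. \emph{Journal of the ACM}, 60(1), 2013.

\bibitem[CW18]{CW18} W.-N.~Chen and I-H.~Wang. Anonymous heterogeneous distributed detection: Optimal decision rules, error exponents, and the price of anonymity. arXiv:1805.03554, 2018.

\bibitem[DKS18]{DKS18} I.~Diakonikolas, D.~M.~Kane, and A.~Stewart. Sharp bounds for generalized uniformity testing. In \emph{NeurIPS}, 2018. arXiv:1709.02087.

\bibitem[DP15]{DP15} C.~Daskalakis and C.~Papadimitriou. Sparse covers for sums of indicators. \emph{Probability Theory and Related Fields}, 162, 2015.

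\bibitem[Gao18]{Gao18} C.~Gao. Goodness-of-fit tests for random partitions via symmetric polynomials. \emph{Journal of Machine Learning Research}, 19, 2018.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{Journal of the ACM}, 45(4), 1998.

\bibitem[HN24]{HNW24} Y.~Han and J.~Niles-Weed. Approximate independence of permutation mixtures. arXiv:2408.09341, 2024.

\bibitem[PW19]{PW19} Y.~Polyanskiy and Y.~Wu. Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616, 2019.

\bibitem[Roo99]{Roos99} B.~Roos. On the rate of multivariate Poisson convergence. \emph{Journal of Multivariate Analysis}, 69(1), 1999.

\bibitem[Roo00]{Roos00} B.~Roos. Binomial approximation to the Poisson binomial distribution: The Krawtchouk expansion. \emph{Theory of Probability and Its Applications}, 45(2), 2000.

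\bibitem[RRSS09]{RRSS09} S.~Raskhodnikova, D.~Ron, A.~Shpilka, and A.~Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM Journal on Computing}, 39(3), 2009.

\bibitem[Val11]{Val11} P.~Valiant. Testing symmetric properties of distributions. \emph{SIAM Journal on Computing}, 40(6), 2011.

\bibitem[VV11]{VV11} G.~Valiant and P.~Valiant. The power of linear estimators. In \emph{FOCS}, 2011.

\end{thebibliography}
\end{document}
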